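\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{const}[theorem]{Construction}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\hn}{\widetilde{u}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\title[The Hasse number and the $u$-invariant]{On the gap between the Hasse number and the $u$-invariant}
\author{Claude}
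\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hasse number of a field, if finite, is at most twice its $u$-invariant, and that the factor $2$ is optimal. In fact, for each $r\geq 3$ there is a field with $u$-invariant $2^{r-1}$ and Hasse number $2^r-2$.
\end{abstract}

\maketitle

\section*{Introduction}
A formally real field $F$ has anisotropic quadratic forms of every dimension, so a useful bound on anisotropic forms must take signatures into account. There are two classical ways of doing this. The $u$-\textit{invariant} $u(F)$ of Elman and Lam \cite{EL} is the supremum of the dimensions of anisotropic torsion forms over $F$. The \textit{Hasse number} $\hn(F)$ is the supremum of the dimensions of anisotropic forms that are indefinite at every ordering of $F$ (see \cite{ELP, EP}). In other words, $\hn(F)$ is the dimension above which isotropy can be tested over the real closures of $F$. We always have $u(F)\leq\hn(F)$, with equality if $F$ is not formally real. This article addresses the following problem: if $\hn(F)$ is finite, how much larger than $u(F)$ can it be?

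The problem goes back to Elman and Prestel, who showed that $\hn(F)$ is finite if and only if $u(F)$ is finite and $F$ has the effective diagonalization property, and who bounded $\hn(F)$ in terms of $u(F)$ in that case \cite{EP}. Better estimates were obtained by Hoffmann \cite[Section~3]{Hof10}. He proved that $\hn(F)\leq \frac12 p(F)(u(F)+2)$ for a formally real field of finite Hasse number, where $p(F)$ is the Pythagoras number. Since $p(F)$ can be as large as $u(F)$, the resulting bound is quadratic in $u(F)$.

The known examples are far from this bound. Merkurjev's method of iterated function fields \cite{Mer} produces fields of every even $u$-invariant, and it has since been used to realize many odd values \cite{Izh, Vis, Kar}, but these constructions are not designed to separate the two invariants. Versions of the method for real fields, due to Hornix \cite{Hor}, Lam \cite{Lam89}, and Hoffmann \cite{Hof01}, give fields with $(u,\hn)=(2n,2n+2)$ for $n\geq 2$, and Hoffmann has also realized the pair $(8,12)$ (see the discussion in \cite{Hof10}). To our knowledge, no other pair with $u<\hn<\infty$ has been realized. In particular, it has been open whether $\hn-u$ can be finite and larger than $4$, and also whether $\hn$ admits any linear bound in terms of $u$. We answer both questions (see Theorems \ref{upper bound} and \ref{realization} for more precise statements).

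\begin{maintheorem}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $F$ is a field of characteristic $\ne 2$ with $\hn(F)<\infty$, then $\hn(F)\leq 2u(F)$.
\item For each integer $r\geq 3$ and each even integer $m$ with $2^{r-1}\leq m\leq 2^r-2$, there is a uniquely ordered field $F$ with $u(F)=m$ and $\hn(F)=2^r-2$.
\end{enumerate}
\end{maintheorem}

By (a), the integers $m$ in (b) are the only $u$-invariants that a field of Hasse number $2^r-2$ can have. It also follows that every even integer $\geq 0$ occurs as a difference $\hn(F)-u(F)$, and that the finite ratios $\hn(F)/u(F)$ form a dense subset of the interval $[1,2]$.

Like the earlier upper bounds, part (a) is proved by comparing a given form with a standard form having the same signatures. The additional ingredient is a lemma that finds a totally negative common value of several binary forms, by taking a norm from a multiquadratic extension. For part (b) we run Merkurjev's construction inside $\RR$. Anisotropy of the large indefinite form is detected by a theory obtained from algebraic cobordism and a Lubin--Tate formal group. The point is that, modulo old classes, every new class arising in the tower is a $2$-power multiple of a class defined over $\RR$. Cobordism was first applied to the $u$-invariant by Vishik \cite{Vis}, and our computations on quadrics are close to those in \cite{VY, GLPS}.

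The article is organized as follows. Section \ref{background} fixes notation and states the results on orderings and on cobordism that we quote. Section \ref{preliminaries} contains an isotropy criterion for fields with effective diagonalization, followed by results about cobordism classes on quadrics. The tower of fields is built in Section \ref{main construction}, and the Main Theorem is proved in Section \ref{proof}. Section \ref{examples} gives examples, an application to the length of a field, and the questions that we leave open.

\section{Background and notation}
\label{background}
Fields have characteristic $\neq 2$ and quadratic forms are non-degenerate. We refer to \cite{Lam, EKM} for the basic theory. We write $\simeq$ for isometry, $n\times\varphi$ for the orthogonal sum of $n$ copies of $\varphi$, and $K(\psi)$ for the function field of the projective quadric of a form $\psi$ over $K$ with $\dim\psi\geq 3$.

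Let $F$ be a \textit{real} (i.e., formally real) field with space of orderings $X_F$, and let $F_P$ be the real closure at $P\in X_F$. A form $\varphi$ has \textit{type} $(n^+,n^-)$ at $P$ if a diagonalization of $\varphi$ has $n^+$ positive and $n^-$ negative entries at $P$. The type is a locally constant function of $P$. The form is \textit{totally indefinite} if $n^+,n^-\geq 1$ at every ordering. By Pfister's local-global principle \cite[Chapter~VIII]{Lam}, it is torsion in the Witt ring $W(F)$ if and only if $n^+=n^-$ at every ordering. In particular $u(F)$ is even or infinite.

The field $F$ has the \textit{strong approximation property} (SAP) if for each clopen subset $U\subseteq X_F$ there is an element of $F^\times$ that is negative exactly on $U$. It has \textit{effective diagonalization} (ED) if every form over $F$ is isometric to a form $\qf{b_1,\ldots,b_n}$ such that, at each ordering, $b_i>0$ implies $b_{i+1}>0$ \cite{Ware}. We use the following three facts about a real field $F$.
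\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $\hn(F)<\infty$, then $F$ has ED \cite[Theorem~2.5]{EP}.
\item\label{E2} If $F$ has ED, then $F$ has SAP \cite{Ware, PW}.
\item\label{E3} The field $F$ has ED if and only if, for every valuation on $F$ with real residue field, the value group $\Gamma$ satisfies $|\Gamma/2\Gamma|\leq 2$, and the residue field is euclidean whenever $|\Gamma/2\Gamma|=2$ \cite{PW}.
\end{enumerate}

For a smooth quasi-projective variety $X$ over a field $K$ of characteristic $0$, let $\Omega_*(X)$ be the algebraic cobordism of Levine and Morel \cite{LM}, graded by dimension. It is generated by the classes $[Z\to X]$ of projective morphisms with $Z$ smooth. It has pull-backs and projective push-forwards, which commute with field extensions and satisfy the projection formula and transversal base change. It is homotopy invariant, and restriction to an open subset, or to the generic fiber of a dominant morphism, is surjective. We also use the following facts \cite[Chapter~4]{LM}.
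\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\Omega_*(\Spec K)$ is the Lazard ring $\LL=\bigoplus_{i\geq 0}\LL_i$, and $\Omega_*(X)\otimes_\LL\ZZ=\CH_*(X)$. In particular $\Omega_0(X)=\CH_0(X)$.
\item\label{C2} (Generalized degree formula.) If $X$ is irreducible, the $\LL$-module $\Omega_*(X)$ is generated by $1=[X\to X]$ and classes $[Z\to X]$ with $\dim Z<\dim X$.
\end{enumerate}

Fix a power $q=2^j\geq 2$ and put
\[
w=q-1.
\]
Let $R$ be the ring of integers of the unramified extension of $\QQ_2$ of degree $j$. It is a discrete valuation ring with uniformizer $2$. By \cite{LT} there is a formal group law $G(x,y)=\sum a_{ik}x^iy^k$ over $R$ whose multiplication by $2$ is
\[
[2](x)=2x+x^q,
\]
and $x\mapsto\zeta x$ is an automorphism of $G$ for a primitive $w$-th root of unity $\zeta\in R$. Hence $a_{ik}=0$ unless $w$ divides $i+k-1$. Since $\LL$ is generated by the coefficients of the universal law, the homomorphism $\LL\to R$ classifying $G$ satisfies
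\begin{equation}
\label{vanishing}
\LL_i\longrightarrow R\ \text{ is zero for } 0<i<w.
\end{equation}
We set $A(X)=\Omega_*(X)\otimes_\LL R$, regarded as an ungraded $R$-algebra. If $Y$ is smooth and projective over a subfield $K\subseteq\CC$, and $K\subseteq E\subseteq\CC$, we write
\[
\Lambda_E(Y)=\operatorname{im}\bigl(A(Y_E)\to A(Y_\CC)\bigr)
\]
for the $R$-module of $E$-\textit{rational classes}.

Finally, let $Q$ be a smooth projective quadric of dimension $d\geq 1$ over $\CC$. Let $h$ be the class of a hyperplane section, and for $0\leq i\leq d/2$ let $l_i$ be the class of a chosen $i$-dimensional linear subspace of $Q$. We put $l_i=0$ for $i<0$. Since $Q$ is cellular, the classes $h^i$ and $l_i$ with $0\leq i\leq d/2$, which form a basis of $\CH_*(Q)$, also form an $\LL$-basis of $\Omega_*(Q)$ (see, e.g., \cite{VY, GLPS}). They therefore form an $R$-basis of $A(Q)$.

\section{Preliminary results}
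\label{preliminaries}
We first treat fields with effective diagonalization. The next two lemmas are standard.

\begin{lemma}
\label{going up}
If $F$ has ED, then every real multiquadratic extension of $F$ of finite degree has ED, and hence SAP.
\end{lemma}
\begin{proof}
By induction it suffices to consider a real quadratic extension $M/F$. Take a valuation on $M$ with real residue field and value group $\Gamma'$, and let $\Gamma$ be the value group of its restriction to $F$. These groups are torsion free and $\Gamma$ has finite index in $\Gamma'$, so $|\Gamma'/2\Gamma'|=|\Gamma/2\Gamma|\leq 2$. If this order is $2$, then the residue field of $F$ is euclidean by \ref{E3}. The residue field of $M$ is a real extension of it of degree at most $2$, so the two residue fields coincide. Now apply \ref{E3} and \ref{E2} to $M$.
\end{proof}

\begin{lemma}
\label{signs}
Let $F$ be a real field with ED, let $\varphi$ be a form over $F$, and let $c_1,\ldots,c_s\in F^\times$. Suppose that $\qf{c_1,\ldots,c_s}$ is a subform of $\varphi$ over every real closure of $F$. Then there are totally positive $x_1,\ldots,x_s\in F^\times$ such that $\qf{c_1x_1,\ldots,c_sx_s}$ is a subform of $\varphi$.
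\end{lemma}
\begin{proof}
The form $c_1\varphi$ is not negative definite at any ordering, so the last entry $x_1$ of an effective diagonalization of $c_1\varphi$ is totally positive. Thus $\varphi\simeq\qf{c_1x_1}\perp\varphi'$, and $\qf{c_2,\ldots,c_s}$ is a subform of $\varphi'$ over every real closure. The claim follows by induction on $s$.
\end{proof}

The following lemma is what makes the bound in the Main Theorem linear.

\begin{lemma}
\label{common value}
Let $F$ be a real field with ED, let $c\in F^\times$, and let $x_1,\ldots,x_a\in F^\times$ be totally positive. Then there is a totally positive $z\in F^\times$ such that each of the forms $\qf{c,-x_i}$ represents $-z$.
\end{lemma}
\begin{proof}
We may assume $a\geq 1$. If $c$ is totally negative, take $z=-c$. Otherwise, put $d_i=cx_i$, so that $\qf{c,-x_i}\simeq c\qf{1,-d_i}$, and let $M=F(\sqrt{d_1},\ldots,\sqrt{d_a})$. After renumbering, $M=F(\sqrt{d_1},\ldots,\sqrt{d_s})$ with $[M:F]=2^s$. An ordering $P$ of $F$ extends to $M$ if and only if $c>_P0$. In that case it has exactly $2^s$ extensions, one for each choice of signs of $\sqrt{d_1},\ldots,\sqrt{d_s}$. In particular $M$ is real.

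Let $U\subseteq X_M$ be the clopen set on which $\sqrt{d_1},\ldots,\sqrt{d_s}$ are all positive. By Lemma \ref{going up} there is $\mu\in M^\times$ that is negative exactly on $U$. Put $\nu=N_{M/F}(\mu)$. If $c>_P0$, then $M\otimes_FF_P\cong F_P^{2^s}$ and exactly one component of $\mu$ is negative, so $\nu<_P0$. If $c<_P0$, then $M\otimes_FF_P$ is a product of copies of $F_P(\sqrt{-1})$, so $\nu>_P0$. Hence $z=-c\nu$ is totally positive.

Each form $\qf{1,-d_i}$ represents $\nu$. This is clear if $d_i$ is a square, and otherwise it follows from transitivity of the norm for $F\subseteq F(\sqrt{d_i})\subseteq M$. Therefore $c\qf{1,-d_i}$ represents $c\nu=-z$.
\end{proof}

\begin{prop}
\label{criterion}
Let $F$ be a real field with ED and $u(F)=2a<\infty$. Let $N\geq a$ be an integer such that $N\times\qf{z}\simeq N\times\qf{1}$ for all totally positive $z\in F^\times$. Let $c\in F^\times$ and put
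\[
\rho=\qf{1,-1}\perp (N\times\qf{1})\perp (a\times\qf{c}).
\]
Then every form $\psi$ over $F$ that has the same type as $\rho$ at each ordering is isotropic.
\end{prop}
\begin{proof}
The form $\psi\perp-\rho$ is torsion, so its anisotropic part has even dimension at most $2a$. Adding hyperbolic planes, we find a torsion form $\tau$ of dimension exactly $2a$ with $\psi=\rho+\tau$ in $W(F)$. By Lemma \ref{signs} we can write $\tau\simeq\qf{-x_1,\ldots,-x_a}\perp\tau'$, where the $x_i$ are totally positive and $\dim\tau'=a$. By Lemma \ref{common value} there are a totally positive $z$ and elements $y_i\in F^\times$ with $\qf{c,-x_i}\simeq\qf{-z,y_i}$ for all $i$. In $W(F)$ we now have
\begin{align*}
\psi&=N\times\qf{1}+\sum_{i=1}^a\qf{c,-x_i}+\tau'\\
&=N\times\qf{z}+a\times\qf{-z}+\qf{y_1,\ldots,y_a}+\tau'\\
&=(N-a)\times\qf{z}+\qf{y_1,\ldots,y_a}+\tau'.
\end{align*}
The last expression is the class of a form of dimension $N+a$. Since $\dim\psi=N+a+2$, the form $\psi$ is isotropic.
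\end{proof}

We now turn to rational classes on quadrics. Lemmas \ref{relations}(a) and \ref{generic} are known for general oriented theories (see \cite{GLPS}). We include the short proofs.

\begin{lemma}
\label{relations}
Let $Q$ be the quadric of a form $\psi$ over a field $K\subseteq\RR$, let $d=\dim Q\geq 1$, and let $0\leq i<d/2$. Then the following hold in $A(Q_\CC)$.
\begin{enumerate}[label=(\alph*)]
\item $h^{d-i}=2l_i+l_{i-w}$. Consequently, $l_0\equiv(-2)^tl_{tw}\pmod{\Lambda_K(Q)}$ whenever $0\leq tw<d/2$.
\item $2l_i\in\Lambda_\RR(Q)$.
\item If the Witt index of $\psi_\RR$ is greater than $i$, then $l_i\in\Lambda_\RR(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\iota\colon Q_\CC\to\PP^{d+1}_\CC$ be the inclusion, and write $A(\PP^{d+1}_\CC)=R[H]/(H^{d+2})$. Since $\LL$ has no elements of negative dimension, every element of $\Omega_i(Q_\CC)$ is an $\LL$-linear combination of $l_0,\ldots,l_i$. Moreover $\iota_*l_k=H^{d+1-k}$, so $\iota_*$ is injective on the $R$-span of $l_0,\ldots,l_i$. The equality in (a) therefore follows from
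\[
\iota_*(h^{d-i})=[2](H)\cdot H^{d-i}=2H^{d+1-i}+H^{d+1-(i-w)}.
\]
The congruence follows by applying it with $i=w,2w,\ldots,tw$, because the powers of $h$ are $K$-rational.

The same injectivity shows that every $i$-dimensional linear subspace of $Q_\CC$ has class $l_i$, which gives (c). For (b), regard such a subspace as an $\RR$-variety mapping to $Q_\RR$. Its base change to $\CC$ is the disjoint union of the subspace and its conjugate, and so has class $2l_i$.
\end{proof}

\begin{lemma}
\label{generic}
Let $k_0\subseteq\CC$ be a field, let $n\geq3$, and let $\xi_{ij}\in\CC$, for $1\leq i\leq j\leq n$, be algebraically independent over $k_0$. Let $Y$ be the quadric of the form $\sum\xi_{ij}X_iX_j$ over $k=k_0(\xi_{ij})$. Then $\Lambda_k(Y)$ is spanned over $R$ by the powers of $h$.
\end{lemma}
\begin{proof}
Let $S$ be the affine space over $k_0$ of all quadratic forms in $n$ variables, and let $\mathcal Y\subseteq S\times\PP^{n-1}$ be the universal quadric. Then $\mathcal Y$ is a vector bundle over $\PP^{n-1}$, and $Y$ is the generic fiber of $\mathcal Y\to S$. Hence both maps $A(\PP^{n-1})\to A(\mathcal Y)\to A(Y)$ are surjective.
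\end{proof}

The next lemma supplies a class that is not rational over $\RR$. The first half of its proof is a form of Rost's degree formula (see \cite[Section~4.4]{LM}, and compare the computation for Pfister quadrics in \cite{VY}).

\begin{lemma}
\label{not real}
Let $s\geq 1$, and let $Y$ be the quadric of a form of type $(s+2q,s)$ over $\RR$. Then $l_s\notin\Lambda_\RR(Y)$.
\end{lemma}
\begin{proof}
Let $X$ be the quadric of $(q+1)\times\qf{1}$ over $\RR$. It has dimension $w$ and no real points. We first show that $l_0\notin\Lambda_\RR(X)$. Let $\pi_*\colon A(X_\CC)\to R$ be the push-forward to the point, let $\rk\colon A(X_\CC)\to R$ be the restriction to the generic point, and define an $R$-linear map by
\[
\delta(y)=\pi_*(y)-\rk(y)\,\pi_*(1).
\]
Then $\delta(1)=0$ and $\delta(l_0)=1$. Let $Z\to X$ be a morphism over $\RR$, with $Z$ smooth, projective, and irreducible of dimension less than $w$. The value of $\delta$ on $[Z_\CC\to X_\CC]$ is the image in $R$ of $[Z_\CC]\in\LL_{\dim Z}$. This is $0$ by \eqref{vanishing} if $\dim Z>0$. It is $2$ if $\dim Z=0$, since then $Z=\Spec\CC$. By \ref{C2} we get $\delta(\Lambda_\RR(X))\subseteq 2R$, so $l_0\notin\Lambda_\RR(X)$.

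Now let $U$ be a totally isotropic real subspace of dimension $s$ for the given form, and let $C=Y\cap\PP(U^\perp)$. This is a cone over the quadric $Y_0$ of $2q\times\qf{1}$. It is geometrically integral, and its class in the Chow ring of $Y$ is $h^s$. The Pfister form $2q\times\qf{1}$ is hyperbolic over $\RR(Y_0)$, so its subform $(q+1)\times\qf{1}$ is isotropic over that field. We thus have rational maps $C\dashrightarrow Y_0\dashrightarrow X$, the first of which is dominant. By resolution of singularities there are a smooth projective $\RR$-variety $W$ and morphisms $g\colon W\to Y$ and $f\colon W\to X$ such that $g$ is birational onto $C$.

The class $g^*l_s$ lies in $\Omega_0(W_\CC)=\CH_0(W_\CC)$. By the projection formula, its degree is $\deg(h^s\cdot l_s)=1$. Since $\CH_0(X_\CC)=\ZZ l_0$, we obtain $f_*g^*l_s=l_0$. The map $f_*g^*$ sends $\Lambda_\RR(Y)$ into $\Lambda_\RR(X)$, so $l_s\notin\Lambda_\RR(Y)$.
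\end{proof}

We end this section by bounding the classes that become rational over the function field of a quadric.

\begin{prop}
\label{new classes}
Let $K\subseteq\RR$ be a field, let $\psi$ be a form over $K$ with $\dim\psi\geq3$ and quadric $Q$, and let $K'$ be the image of a $K$-embedding $K(\psi)\to\RR$. Suppose that
\[
l_0\in\Lambda_K(Q)+2^t\Lambda_\RR(Q)
\]
for some $t\geq 1$. Then for every smooth projective variety $Y$ over $K$,
\[
\Lambda_{K'}(Y)\subseteq\Lambda_K(Y)+2^t\Lambda_\RR(Y).
\]
\end{prop}
\begin{proof}
The embedding corresponds to a point $x\in Q(\RR)$ lying over the generic point of $Q$. The module $\Lambda_{K'}(Y)$ is spanned by the classes $[Z_\CC\to Y_\CC]$, where $Z$ is a smooth projective irreducible variety over $K'\cong K(Q)$ with a morphism to $Y_{K'}$. Given such a $Z$, spread it out over $Q$ and resolve singularities away from the generic fiber. This gives a smooth projective $K$-variety $W$ with morphisms $f\colon W\to Y$ and $g\colon W\to Q$, such that the generic fiber of $g$, with its map to $Y_{K'}$, is $Z$.

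The morphism $g$ is smooth over a dense open subset of $Q$ defined over $K$, and $x$ lies in this subset. The fiber of $g_\CC$ over $x$ is $Z_\CC$, and the class of $x$ is $l_0$. By transversal base change,
\[
[Z_\CC\to Y_\CC]=f_*g^*(l_0).
\]
The map $f_*g^*\colon A(Q_\CC)\to A(Y_\CC)$ is $R$-linear. Since $f$ and $g$ are defined over $K$, it sends $\Lambda_K(Q)$ into $\Lambda_K(Y)$ and $\Lambda_\RR(Q)$ into $\Lambda_\RR(Y)$. The claim now follows from the hypothesis on $l_0$.
\end{proof}

\section{The main construction}
\label{main construction}
The following is a version of Merkurjev's tower \cite{Mer}. Related towers of real fields appear in \cite{Hor, Hof99, Hof01}. We keep every field of the tower inside $\RR$, so that all rational classes can be compared with those defined over one real closed field.

This is possible for the following reason. Let $K\subseteq\RR$ be countable, and let $\psi$ be a form over $K$ of dimension at least $3$ that is indefinite over $\RR$, with quadric $Q$. Then $Q(\RR)$ is a non-empty manifold of dimension $\dim Q$, and each of the countably many proper closed $K$-subvarieties of $Q$ meets it in a set of measure zero. A point outside all of them gives a $K$-embedding $K(\psi)\to\RR$.

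\begin{const}
\label{construction}
Let $k\subseteq\RR$ be a countable field, and let $2\leq m\leq n$ be integers with $m$ even. Call a form $\psi$ over a subfield of $\RR$ \emph{admissible} if either
\begin{enumerate}[label=(\Roman*)]
\item $\dim\psi=m+2$ and $\psi_\RR$ is hyperbolic, or
\item $\dim\psi=n+1$ and $\psi_\RR$ is indefinite.
\end{enumerate}
Choose fields $k=K_0\subseteq K_1\subseteq\cdots\subseteq\RR$ and admissible forms $\psi_i$ over $K_i$ such that $K_{i+1}$ is the image of a $K_i$-embedding $K_i(\psi_i)\to\RR$. Each $K_i$ is countable, so by a diagonal enumeration we may arrange that every admissible form over every $K_i$ is used, after scalar extension, as $\psi_j$ for some $j\geq i$. Let $F=\bigcup_{i\geq0}K_i$.
\end{const}

\begin{prop}
\label{invariants}
The field $F$ of Construction \ref{construction} is uniquely ordered, $u(F)\leq m$, and $\hn(F)\leq n$.
\end{prop}
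\begin{proof}
Every admissible form over $F$ is defined over some $K_i$, and is therefore isotropic over $F$. In particular, if $x\in F$ is a positive real number, then $(n\times\qf{1})\perp\qf{-x}$ is isotropic, so $x$ is a sum of squares in $F$. Thus the ordering induced by $\RR$ is the only ordering of $F$.

A torsion form over $F$ of dimension greater than $m$ has a subform of kind (I), and a totally indefinite form of dimension greater than $n$ has a subform of kind (II). All such forms are therefore isotropic.
\end{proof}

\section{Proof of the main theorem}
\label{proof}
We begin with part (a). There is nothing to prove if $F$ is not real, since then $\hn(F)=u(F)$. For real fields we have the following more precise statement.

\begin{theorem}
\label{upper bound}
Let $F$ be a real field with $\hn(F)<\infty$. Let $N$ be an integer with $u(F)/2\leq N\leq u(F)$ such that $N\times\qf{z}\simeq N\times\qf{1}$ for all totally positive $z\in F^\times$. Then
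\[
\hn(F)\leq u(F)+N.
\]
If $u(F)=0$ one may take $N=0$, and otherwise one may take for $N$ the largest power of $2$ not exceeding $u(F)$. In particular, $\hn(F)\leq 2u(F)$.
\end{theorem}
\begin{proof}
Suppose first that $N$ is the largest power of $2$ not exceeding $u(F)>0$. For $z$ totally positive, $N\times\qf{1,-z}$ is a torsion Pfister form of dimension $2N>u(F)$. It is therefore isotropic, hence hyperbolic. So this $N$ satisfies the hypotheses.

Now let $N$ be any integer satisfying the hypotheses, and write $u(F)=2a$. By \ref{E1} and \ref{E2}, the field $F$ has ED and SAP. Let $\varphi$ be a totally indefinite form with $\dim\varphi\geq 2a+N+1$, and let $(n_P^+,n_P^-)$ be its type at $P$. We must show that $\varphi$ is isotropic. Using SAP, we scale $\varphi$ so that $n_P^+\geq n_P^-$ for all $P$, and then choose $c\in F^\times$ such that
\[
c>_P0\quad\text{if and only if}\quad n_P^-\leq a.
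\]
We claim that $\rho=\qf{1,-1}\perp(N\times\qf{1})\perp(a\times\qf{c})$ is a subform of $\varphi$ over every real closure $F_P$.

If $c>_P0$, then $\rho$ has type $(N+a+1,1)$ at $P$. Here $n_P^+\geq\dim\varphi-a\geq N+a+1$, and $n_P^-\geq1$ because $\varphi$ is totally indefinite. If $c<_P0$, then $\rho$ has type $(N+1,a+1)$ at $P$. Here $n_P^-\geq a+1$, and $n_P^+\geq\frac12\dim\varphi>a+N/2\geq N$. This proves the claim.

By Lemma \ref{signs}, $\varphi$ has a subform with the same type as $\rho$ at every ordering. That subform is isotropic by Proposition \ref{criterion}.
\end{proof}

Part (b) of the Main Theorem is the case $q=2^{r-2}$, $t=1$ of the next result.

\begin{theorem}
\label{realization}
Let $q\geq 2$ be a power of $2$, let $t\geq 1$, and put $n=2(t+1)(q-1)+2$. For every even integer $m$ with $n-2(q-1)\leq m\leq n$, there is a uniquely ordered countable field $F\subseteq\RR$ with $u(F)=m$ and $\hn(F)=n$.
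\end{theorem}

As before we write $w=q-1$, so that $n=2tw+2q$. The anisotropic form of dimension $n$ will come from the following lemma.

\begin{lemma}
\label{obstruction}
Let $k\subseteq\RR$ be a field, let $\varphi$ be a form over $k$ that has type $(tw+2q,tw)$ over $\RR$, and let $Y$ be its quadric. Suppose that $\Lambda_k(Y)$ is spanned by the powers of $h$. Then
\[
l_0\notin\Lambda_k(Y)+2^t\Lambda_\RR(Y).
\]
\end{lemma}
\begin{proof}
We have $\dim Y=2e$ with $e=(t+1)w$. By Lemma \ref{relations}(a), the module $\Lambda_k(Y)$ is spanned by the basis elements $1,h,\ldots,h^e$ together with the elements $2l_i+l_{i-w}$ for $0\leq i<e$. Hence $B=A(Y_\CC)/\Lambda_k(Y)$ is the $R$-module with generators $l_0,\ldots,l_e$ and relations $2l_i+l_{i-w}=0$ for $0\leq i<e$. Each residue class modulo $w$ contains exactly $t+1$ of the indices $0,\ldots,e-1$. Therefore
\[
B=R\,l_e\oplus\bigoplus_{i=tw}^{e-1}(R/2^{t+1}R)\,l_i,\qquad\text{and}\qquad l_0=(-2)^tl_{tw}\ \text{ in } B.
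\]
In particular, the elements of $B$ killed by $2^t$ are the linear combinations of the $2l_i$ with $tw\leq i<e$.

Suppose that $l_0\equiv(-2)^ty\pmod{\Lambda_k(Y)}$ for some $y\in\Lambda_\RR(Y)$. Then the image of $l_{tw}-y$ in $B$ is killed by $2^t$, so
\[
l_{tw}-y\in\Lambda_k(Y)+\sum_{i<e}R\cdot2l_i.
\]
The right side is contained in $\Lambda_\RR(Y)$ by Lemma \ref{relations}(b). Thus $l_{tw}\in\Lambda_\RR(Y)$, which contradicts Lemma \ref{not real} with $s=tw$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Write $m=2a$. The assumption on $m$ gives $a\geq tw+1\geq 2$. We first choose a base field carrying two forms $\theta$ and $\varphi$, of dimensions $m$ and $n$.

Let $\alpha_1,\beta_1,\ldots,\alpha_{a-1},\beta_{a-1}$ be algebraically independent positive real numbers, and let $k_0$ be the field they generate over $\QQ$. The tensor product $D$ of the quaternion algebras $(\alpha_i,\beta_i)$ is a division algebra of degree $2^{a-1}$ over $k_0$. Add the norm forms of these quaternion algebras one at a time, each time scaling the new summand so that the sum is isotropic and then removing one hyperbolic plane. This yields a form $\theta$ of dimension $2a$ with trivial discriminant and Clifford invariant $[D]$. All the norm forms are hyperbolic over $\RR$, hence so is $\theta$.

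The real forms of type $(tw+2q,tw)$ make up a non-empty open subset of the space of all real forms in $n$ variables. We may therefore choose such a form $\varphi=\sum\xi_{ij}X_iX_j$ whose coefficients are algebraically independent over $k_0$. Let $k=k_0(\xi_{ij})$, and let $Y$ be the quadric of $\varphi$ over $k$. Apply Construction \ref{construction} to $k$, $m$, and $n$, obtaining $K_i$, $\psi_i$, and $F$. By Proposition \ref{invariants}, the field $F$ is uniquely ordered, so $\theta_F$ is torsion and $\varphi_F$ is totally indefinite. By the same proposition, it remains to show that both forms are anisotropic over every $K_i$.

For $\theta$ we use Merkurjev's argument \cite{Mer}. A division algebra of degree $2^{a-1}$ remains a division algebra over purely transcendental extensions, and over function fields of forms of dimension at least $2a+1$ \cite[Corollary~30.9]{EKM}. Every admissible form has dimension at least $2a+1$, so $D_{K_i}$ is a division algebra for all $i$. The Clifford invariant of an isotropic form of dimension $2a$ and trivial discriminant has index at most $2^{a-2}$. Hence $\theta_{K_i}$ is anisotropic.

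For $\varphi$, let $Q_i$ be the quadric of $\psi_i$. We claim that
\begin{equation}
\label{point class}
l_0\in\Lambda_{K_i}(Q_i)+2^t\Lambda_\RR(Q_i).
\end{equation}
Suppose that $\psi_i$ is of kind (I). Then $\dim Q_i=m>2tw$, so Lemma \ref{relations}(a) gives $l_0\equiv(-2)^tl_{tw}$ modulo $\Lambda_{K_i}(Q_i)$. Since $\psi_i$ is hyperbolic over $\RR$, Lemma \ref{relations}(c) gives $l_{tw}\in\Lambda_\RR(Q_i)$. Suppose instead that $\psi_i$ is of kind (II). Then $\dim Q_i=n-1>2(t+1)w$, so $l_0\equiv(-2)^{t+1}l_{(t+1)w}$ modulo $\Lambda_{K_i}(Q_i)$, and $2l_{(t+1)w}\in\Lambda_\RR(Q_i)$ by Lemma \ref{relations}(b). This proves \eqref{point class} in both cases.

By \eqref{point class}, Proposition \ref{new classes}, and induction on $i$, we have
\[
\Lambda_{K_i}(Y)\subseteq\Lambda_k(Y)+2^t\Lambda_\RR(Y)\qquad\text{for all } i\geq0.
\]
Lemmas \ref{generic} and \ref{obstruction} now show that $l_0\notin\Lambda_{K_i}(Y)$. A $K_i$-point of $Y$ would have class $l_0$, so $\varphi_{K_i}$ is anisotropic. We conclude that $u(F)=m$ and $\hn(F)=n$.
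\end{proof}

\section{Examples and further consequences}
\label{examples}
We first spell out the two smallest cases of Theorem \ref{realization}.

\begin{example}[Fields with $\hn-u=2$]
For $q=2$ the law $G$ is multiplicative, and $A$ is $K_0$ with $2$-adic coefficients. Theorem \ref{realization} then gives the pairs $(u,\hn)=(2t+2,2t+4)$ for $t\geq1$. These are the pairs previously obtained from Clifford algebras \cite{Hor, Lam89, Hof01}.
\end{example}

\begin{example}[Fields with $\hn-u=6$]
For $q=4$ we obtain the pairs $(u,\hn)=(6t+2,6t+8)$ for $t\geq1$. When $t=1$, a generic form of type $(11,3)$ stays anisotropic while all forms of type $(5,5)$ are made isotropic, and the resulting field has $(u,\hn)=(8,14)$. Theorem \ref{upper bound} shows that a finite Hasse number is at most $16$ when $u=8$.
\end{example}

Becher and Leep \cite{BL} define the \textit{length} $\ell(F)$ of a real field to be the least integer $s$ such that every totally positive definite form of dimension $s$ represents all totally positive elements. For fields of finite Hasse number, our arguments give a linear bound for this invariant as well, again with the optimal leading constant.

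\begin{prop}
\label{length}
Let $F$ and $N$ be as in Theorem \ref{upper bound}. Then
\[
\ell(F)\leq \tfrac12u(F)+N+1\leq\tfrac32u(F)+1.
\]
For each $r\geq3$ there is a real field $F$ with $\hn(F)<\infty$, $u(F)=2^{r-1}$, and $\ell(F)\geq\frac32u(F)$.
\end{prop}
\begin{proof}
Write $u(F)=2a$. If $\sigma$ is totally positive definite of dimension $a+N+1$ and $x$ is totally positive, then $\sigma\perp\qf{-x}$ is isotropic by Proposition \ref{criterion} with $c=1$. This gives the upper bound.

For the second claim, take $q=2^{r-2}$, $t=1$, and $m=2q$ in the proof of Theorem \ref{realization}. The resulting field is uniquely ordered and has an anisotropic form of type $(3q-1,q-1)$. Hence some positive definite form of dimension $3q-1$ fails to represent some positive element, and $\ell(F)\geq3q$.
\end{proof}

\begin{remark}
\label{strict}
If $F$ is uniquely ordered and $u(F)=2a>0$, the inequality $\hn(F)\leq u(F)+N$ of Theorem \ref{upper bound} is strict. Indeed, let $\varphi$ be an anisotropic indefinite form, scaled so that its type $(n^+,n^-)$ satisfies $n^+\geq n^-$. Then $n^-\leq a$ by the definition of $u(F)$, and $n^+\leq a+N$ by Proposition \ref{length}. If both were equalities, then $\varphi\perp(N\times\qf{-1})$ would be torsion. Comparing dimensions, we would get $\varphi\simeq(N\times\qf{1})\perp\tau$ with $\tau$ of type $(a,a)$. Such a form is isotropic, because $N\times\qf{1}$ represents every positive element.
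\end{remark}

\begin{remark}
We have not determined all pairs $(u,\hn)$. When $u\geq4$ is a power of $2$, the Main Theorem shows that the largest finite Hasse number of a field with that $u$-invariant is $2u-2$, $2u-1$, or $2u$. Remark \ref{strict} excludes the last value for uniquely ordered fields, but we do not know whether $2u-2$ is always the maximum. Our construction also produces only even Hasse numbers, and we do not know whether $\hn(F)-u(F)$ can be an arbitrary odd number.
\end{remark}

\end{document}
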